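\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\LL}{\mathbb L}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\cris}{\mathrm{cris}}
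\newcommand{\zc}{\mathrm{zc}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Crystalline comparison for proper morphisms]{Crystalline comparison isomorphisms for arbitrary proper morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the relative crystalline comparison theorem from proper smooth morphisms to all proper morphisms of smooth $p$-adic formal schemes, with crystalline coefficients and over a base field of any ramification. The direct images are then constructible complexes on the generic fiber and arithmetic $\cD$-modules on the special fiber. We compare them, compatibly with Galois action and Frobenius, through a period sheaf built from differential operators. In the derived category no further hypothesis is needed. When the generic fiber of the morphism and the coefficients are algebraic, the comparison holds for each perverse direct image separately. This is deduced from a vanishing theorem of Artin type and a count of lengths based on hard Lefschetz and duality.
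\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}

\begin{itemize}
\item The base field $k$ is complete and discretely valued of characteristic $0$, with perfect residue field $\kappa$ of characteristic $p$, uniformizer $\pi$ and absolute ramification index $e$. We put $W=W(\kappa)$, with Frobenius $\sigma$, and $k_0=W[1/p]$. The completed algebraic closure of $k$ is $C$, and $G_k$ is the absolute Galois group.

\item We fix $n\geq 0$ with $p^n\geq e$, and $\varpi\in\cO_C^\flat$ with $(\varpi^\sharp)^{p^n}=p$. As usual $\epsilon=(1,\zeta_p,\dots)$, $\mu=[\epsilon]-1$ and $t=\log[\epsilon]$.

\item Smooth formal schemes are $p$-adic, quasi-compact, separated and equidimensional. For such a formal scheme $\cX$ over $\cO_k$, we write $X$ for the adic generic fiber, $d_X$ for its dimension and $\cX_0$ for the special fiber. We call $\cX$ \emph{small} if it is affine, connected and \'etale over a formal torus. Then $\cX=\Spf(R_0\otimes_W\cO_k)$, with $R_0$ $p$-completely \'etale over $W\{T_1^{\pm1},\dots,T_d^{\pm1}\}$.

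\item The categories $D^b_{\zc}(X,\Zp)$ and $D^b_{\zc}(X,\Qp)$ of Zariski-constructible complexes, and the perverse $t$-structure on the second, are those of \cite{BH}. We write $\cF_r=\cF\otimes^L\ZZ/p^r$. Lisse $\Zp$-sheaves are taken modulo torsion. Limits of complexes are homotopy limits.
\end{itemize}

\section{Introduction}

Let $f\colon\cX\to\cY$ be a proper morphism of smooth formal schemes over $\cO_k$, with generic fiber $f_k\colon X\to Y$. Let $\LL$ be a crystalline lisse $\Zp$-sheaf on $X$, associated with an $F$-isocrystal $\cE$ on $\cX_0$.

When $f$ is smooth, the relative form of Fontaine's crystalline conjecture says that $R^if_{k*}\LL$ is crystalline and associated with $R^if_{\cris*}\cE$. For algebraic $f$ this is due to Faltings \cite{Fa}; see also \cite{AI}. Tan and Tong \cite{TT} proved it for formal schemes over an absolutely unramified field, and Guo and Reinecke \cite{GR} over any $k$. Semistable versions are found in \cite{GY} and \cite{DDY}. In all these results $f$ is smooth or log smooth. The same holds for the pushforward theorem in Pentland's prismatic description of sheaves constructible along a normal crossings divisor \cite{Pe}.

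Here we remove the smoothness of $f$. Both $f_k$ and its reduction may have singular fibers, and the reduction may be inseparable. The conclusion must then take another form. The sheaves $R^if_{k*}\LL$ need not be lisse, and they need not be crystalline even if they are lisse. For the $p$-th power map of $\widehat{\mathbb G}_m$, for instance, inertia acts on the stalk of $f_{k*}\Qp$ at $1+\pi$ through a nontrivial finite group.

We use a period ring $B$, which is Colmez's $B_{\max}$ up to a Frobenius twist. For a constructible complex $\cF$ on $Y$ and a crystal $M$ on $\cY_0$, we tensor $\cF$ with the period sheaf of $M$, push forward from $Y_C$ to $\cY_0$, and invert $t$. This gives a complex $\Psi(\cF,M)$ of sheaves of $B$-modules. The crystal $M$ only has to be \emph{quasi-free} (Definition \ref{def.qf}), so it may have infinite rank.

Suppose that $\cP$ is a smooth lift of $\cY_0$ over $W$; one exists if $\cY$ is affine or $e=1$. Letting $M$ run through Berthelot's rings $\widehat\cD^{(m)}_\cP$, we obtain a complex $\Psi^\dagger(\cF)$ of right $\cD^\dagger_{\cP,\mathbb Q}$-modules. We write $f_+\cE$ for the direct image of $\cE$ as a complex of such modules (\S\ref{ss.D}). For $e=1$ and $\cP=\cY$ it is Berthelot's $f_+(\omega_\cX\otimes\cE)$.

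\begin{thm}[see Theorem \ref{thm.main} and Corollary \ref{cor.D}]\label{intro.1}
For every proper $f$ and every quasi-free crystal $M$ on $\cY_0$ there is a functorial isomorphism
\[
\Psi(Rf_{k*}\LL,M)\simeq Rf_*Ru_*(\cE\otimes f^*M)\,\ho\,B,
\]
where $u$ is the projection from the crystalline to the Zariski topos. In particular
\[
\Psi^\dagger(Rf_{k*}\LL[d_X])\simeq f_+\cE\,\ho\,B .
\]
Both isomorphisms respect the $G_k$-action and Frobenius.
\end{thm}

For $\cY=\Spf\cO_k$ and $M=\cO$ this is the absolute comparison theorem. To separate the degrees in general one uses the perverse direct images $P_i={}^p\cH^i(Rf_{k*}\LL[d_X])$, taken with $\Qp$-coefficients. We call $(f_k,\LL)$ \emph{algebraic} if it is the restriction to an open subspace $Y\subset\mathsf Y^{\rm an}$ of a proper morphism $\mathsf X\to\mathsf Y$ of smooth $k$-varieties and of a lisse sheaf on $\mathsf X$. This covers every proper morphism of smooth separated $\cO_k$-schemes of finite type, with coefficients defined on the scheme-theoretic generic fiber.

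\begin{thm}[see Theorem \ref{thm.perv}]\label{intro.2}
If $(f_k,\LL)$ is algebraic, then $\Psi^\dagger(P_i)$ is concentrated in degree $0$ for every $i$, and
\[
\Psi^\dagger(P_i)\simeq\cH^i(f_+\cE)\,\ho\,B,\qquad \Psi^\dagger(P_i)^{G_k}\simeq\cH^i(f_+\cE),
\]
compatibly with Frobenius and, for the first isomorphism, with $G_k$.
\end{thm}

Thus the perverse sheaf $P_i$ functorially determines the arithmetic $\cD$-module $\cH^i(f_+\cE)$ with its Frobenius. For proper $\cY$, this computes $D_\cris$ of each $E_2$-term of the perverse Leray spectral sequence (Corollary \ref{cor.leray}).

Another choice of $M$ in Theorem \ref{intro.1} shows when the classical conclusion survives. For smooth $f$ it gives back the association proved in \cite{TT} and \cite{GR}.

\begin{thm}[see Theorem \ref{thm.lisse}]\label{intro.3}
Let $f$ be proper. Assume that $R^jf_{k*}\LL$ is lisse for $j\leq i$ and crystalline for $j<i$. Then $R^if_{k*}\LL$ is crystalline if and only if $R^if_{\cris*}\cE$ is an $F$-isocrystal of the same rank. In that case the two are associated.
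\end{thm}

Two things are not done here. We do not prove Theorem \ref{intro.2} for all non-algebraic $(f_k,\LL)$, although we expect it to hold. We also do not treat Hodge filtrations: as in \cite{GY}, association refers to Frobenius and Galois action only.

Let us describe the proofs. Theorem \ref{intro.1} follows the plan of \cite{TT}, which combines Scholze's primitive comparison theorem \cite{Sch} with the acyclicity theorem of Andreatta and Brinon \cite{AB}. We prove both with coefficients of infinite rank. The Koszul computation is modelled on \cite{BMS}, and ramification is handled by a Frobenius twist as in \cite{BO83}.

For Theorem \ref{intro.2} we first show that $\Psi^\dagger$ is right $t$-exact. When hard Lefschetz holds, any cohomology of $\Psi^\dagger(P_i)$ in negative degree would then make the sum $\sum_q q\cdot\operatorname{length}\cH^q(f_+\cE)$ negative. By duality the same sum for $\cE^\vee$ would be positive, which right exactness forbids.

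The idea of attaching $\cD$-modules to $p$-adic constructible sheaves by means of period sheaves is not ours. On the generic fiber it is the Riemann--Hilbert functor of Bhatt and Lurie (see \cite{Bh}). Tsuji has lectured on a relation with arithmetic $\cD$-modules for singularities along a normal crossings divisor.

\section{Period sheaves attached to crystals}

Throughout this section $\cX$ is a smooth formal scheme over $\cO_k$.

\subsection{The period ring}
Let $U$ be an affinoid perfectoid in the pro-\'etale site of $X_C$, with $\widehat U=\Spa(S,S^+)$. Let $\bA(U)$ be the $p$-adic completion of $W(S^{\flat+})[Z]$, where $Z=[\varpi]/p$. It has no $p$-torsion. Since $(p,[\varpi])$ is a regular sequence,
\begin{equation}\label{eq.modp}
\bA(U)/p=(S^{\flat+}/\varpi)[Z]=(S^+/\varpi^\sharp)[Z]
\end{equation}
is a polynomial ring.

The Frobenius $\varphi$ extends to $\bA(U)$, and $\varphi^n$ identifies $\bA(U)$ with $\bA_{\max}(U)$. There is a natural map $\bA_\cris(U)\to\bA(U)$, and the endomorphism $\varphi^{n+1}$ of $\bA(U)$ factors through it. Put $A=\bA(\Spa(C,\cO_C))$ and $B=A[1/t]$. Then $A$ is a domain, topologically free over $W$, and $B^{G_k}=k_0$ \cite[\S III.2]{Co}.

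\begin{lemma}\label{lem.t}
We have $\mu\in 2pA$ and $t\in\mu A^\times$. If $a\in\ZZ[1/p]\setminus\ZZ$, then $t\in p([\epsilon]^a-1)A$.
\end{lemma}

\begin{proof}
An element of $W(\cO_C^\flat)$ whose reduction modulo $p$ is divisible by $\varpi$ lies in $pA$. This applies to $\mu/\varphi^{-1}(\mu)$, and for $p=2$ also to $\varphi^{-1}(\mu)$. Hence $\mu\in2pA$, and $t/\mu=\sum_{j\geq0}(-\mu)^j/(j+1)\in1+pA$. The last assertion follows because $[\epsilon]^a-1$ divides $\varphi^{-1}(\mu)$.
\end{proof}

In particular $p$ is invertible in $B$. Let $\cI\subset A$ be the idempotent ideal generated by the $[x]$ with $x$ in the maximal ideal of $\cO_C^\flat$. An $A/p^r$-module is \emph{almost zero} if $\cI$ kills it. It is then killed by $t$, since $\mu\in\cI+p^rA$.

We shall consider towers, indexed by $r$, of complexes of $A/p^r$-modules which are uniformly bounded below. A morphism of towers is a \emph{$t$-isogeny} if, in each degree, the cohomology of its cone is killed by a power of $t$ independent of $r$. This property is preserved by derived direct images. A $t$-isogeny becomes an isomorphism after taking global sections, passing to the limit and inverting $t$.

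\subsection{Quasi-free crystals}
A \emph{crystal} on $\cX_0$ means a crystal in quasi-coherent modules on the big crystalline site of $\cX_0/W$. If $\cX$ is small, a crystal $M$ is the same as a $p$-complete $R_0$-module $M(R_0)$ with an integrable, topologically quasi-nilpotent connection \cite[\S6]{BO}.

\begin{defn}\label{def.qf}
A crystal $M$ is \emph{quasi-free} if there are an integer $c$ and a covering of $\cX$ by small opens, on each of which multiplication by $p^c$ on $M(R_0)$ factors $R_0$-linearly through a topologically free module.
\end{defn}

When working with such an $M$ we only use small opens of this kind. Tensor products and pullbacks of quasi-free crystals are quasi-free.

We represent an $F$-isocrystal by a coherent crystal $\cE$, with $\cE(R_0)$ free of $p$-torsion, together with an isomorphism $F^*\cE[1/p]\simeq\cE[1/p]$. It is quasi-free because $\cE(R_0)[1/p]$ is projective.

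The affinoid perfectoids $U$ lying over the generic fiber of a small open form a basis of the pro-\'etale site of $X_C$. As $\varpi^\sharp$ divides $\pi$, formula \eqref{eq.modp} gives a morphism $\Spec\bA(U)/p\to\cX_0$ for each of them. Thus $\bA(U)/p^r$, with the PD-ideal $(p)$, is an object of the crystalline site. Let $\bA_r(M)$ be the sheaf associated with $U\mapsto M(\bA(U)/p^r)$, and let $\bA_r=\bA_r(\cO)$.

The $p^n$-th power map is an isomorphism $S^+/\varpi^\sharp\simeq S^+/p$ which respects the almost structures. Hence, functorially in $\cX$,
\begin{equation}\label{eq.A1}
\bA_1\simeq\bigoplus_{j\geq0}\cO_X^+/p .
\end{equation}

\begin{lemma}\label{lem.perf}
If $M$ is quasi-free and $U$ is as above, then $M(\bA(U)/p^r)\to R\Gamma(U,\bA_r(M))$ is a $t$-isogeny.
\end{lemma}

\begin{proof}
Lift $R_0/p\to\bA(U)/p$ to a map $R_0\to\bA(U)$. Over $U$ we then have $\bA_r(M)=N\otimes_{R_0}\bA_r$ with $N=M(R_0)$. So the cone is an additive functor of the $R_0$-module $N$.

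For $N=R_0$ the cone is almost zero, by \eqref{eq.A1}, \cite[Lemma 4.10]{Sch} and induction on $r$. Cohomology on $U$ commutes with direct sums, so the same holds for topologically free $N$. In general, multiplication by $p^c$ on the cone factors through an almost zero complex. Hence $t^{c+1}$ kills its cohomology.
\end{proof}

Let $w$ be the projection from the pro-\'etale site of $X_C$ to the Zariski site of $\cX_0$.

\begin{defn}
For $\cF\in D^b_\zc(X_C,\Zp)$ and $M$ quasi-free, put
\[
\Psi(\cF,M)=\Bigl(\varprojlim_r Rw_*\bigl(\cF_r\otimes^L_{\ZZ/p^r}\bA_r(M)\bigr)\Bigr)[1/t].
\]
\end{defn}

This is an exact functor of $\cF$, and it factors through $D^b_\zc(X_C,\Qp)$. Since $\cX_0$ is noetherian, inverting $t$ commutes with taking sections. If $\cF$ is a sheaf, then $\Psi(\cF,M)$ lies in degrees $\geq0$, because $\cF_r$ is a flat sheaf once the torsion of $\cF$ is removed.

If $\cF$ comes from $X$, then $G_k$ acts semilinearly on $\Psi(\cF,M)$. The map $\varphi$ on $\bA(U)/p^r$ covers the absolute Frobenius $F$ of $\cX_0$. It therefore induces a semilinear \emph{Frobenius} $\Psi(\cF,M)\to\Psi(\cF,F^*M)$.

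\section{From crystalline cohomology to pro-\'etale cohomology}

\subsection{Cohomology of the period sheaves}
Let $u_r$ be the projection from the crystalline topos of $\cX_0$ over $W/p^r$ to the Zariski topos. Put
\[
Ru_*M=\varprojlim_rRu_{r*}M,\qquad
Ru_*M\,\ho\,B=\bigl(\varprojlim_rRu_{r*}M\otimes_{W/p^r}A/p^r\bigr)[1/t].
\]
We use the same notation after applying $Rf_*$ or $R\Gamma$.

Let $M\to I^\bullet$ be an injective resolution on the crystalline site over $W/p^r$. For $U$ lying over a small open $\cU$ we have maps
\[
\Gamma(\cU_0,u_{r*}I^\bullet)\lra I^\bullet(\bA(U)/p^r)\longleftarrow M(\bA(U)/p^r).
\]
The second is a quasi-isomorphism, since $M$ is quasi-coherent and the thickening is affine. Sheafifying, we obtain
\[
\alpha_M\colon Ru_{r*}M\otimes_{W/p^r}A/p^r\lra Rw_*\bA_r(M).
\]
The construction applies to bounded complexes of crystals. It is functorial in $M$ and in the thickenings, so it commutes with $G_k$ and Frobenius.

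\begin{prop}\label{prop.local}
If $M$ is quasi-free, then $\alpha_M$ is a $t$-isogeny on sections over every open subset. Hence $Ru_*M\,\ho\,B\simeq\Psi(\Zp,M)$.
\end{prop}

\begin{proof}
By a finite \v Cech covering we may assume that $\cX$ is small, of dimension $d$, and take global sections. Put $N=M(R_0)$, and let $\theta_i$ be the operator $T_i\partial/\partial T_i$ on $N$.

Let $X_\infty\to X_C$ be obtained by adjoining all $p$-power roots of the $T_i$. It is affinoid perfectoid, with Galois group $\Gamma=\bigoplus_i\Zp\gamma_i$, where $\gamma_i[T_j^\flat]=[\epsilon]^{\delta_{ij}}[T_j^\flat]$. By \'etaleness there is a unique lift $R_0\to\bA(X_\infty)$ sending $T_i$ to $[T_i^\flat]$. It gives
\[
M(\bA(X_\infty)/p^r)=\bigoplus_{a\in(\ZZ[1/p]\cap[0,1))^d}(N\otimes_WA/p^r)\,[T^\flat]^a .
\]
Indeed, it suffices to check this for $M=\cO$ and $r=1$, where it follows from \eqref{eq.modp}.

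In the same way, the value of the presheaf on $X_\infty\times\Gamma^j$ is the module of locally constant maps from $\Gamma^j$ to this discrete $\Gamma$-module. Apply Lemma \ref{lem.perf} to the \v Cech nerve of $X_\infty$. It shows that, up to $t$-isogeny, $R\Gamma(X_C,\bA_r(M))$ is the Koszul complex of the operators $\gamma_i-1$ on the direct sum above.

By Taylor's formula, $\gamma_i$ acts on the summand of index $a$ as
\[
[\epsilon]^{a_i}\sum_{j\geq0}\frac{\mu^j}{j!}\,\theta_i(\theta_i-1)\cdots(\theta_i-j+1)
=[\epsilon]^{a_i}\exp(t\theta_i)=[\epsilon]^{a_i}(1+t\theta_iv_i).
\]
Here $v_i=\sum_{j\geq0}t^j\theta_i^j/(j+1)!$ converges and is congruent to $1$ modulo $p$, because $t\in2pA$. If $a_i\neq0$, Lemma \ref{lem.t} shows that $\gamma_i-1$ is $[\epsilon]^{a_i}-1$ times an automorphism commuting with $\Gamma$. So $t$ kills the cohomology of every summand with $a\neq0$.

The summand $a=0$ gives a complex isomorphic to the Koszul complex of the $t\theta_i$. The Koszul complex of the $\theta_i$ is the de Rham complex of $N\otimes A/p^r$. Multiplication by $t^j$ and by $t^{d-j}$ in degree $j$ gives maps between these two complexes in both directions, with composites $t^d$.

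Suppose first that the de Rham complex of $N/p^r$ has no higher cohomology for any $r$. Then the target of $\alpha_M$ has its higher cohomology killed by powers of $t$ independent of $r$. In degree $0$, up to $t$-isogeny, $\alpha_M$ is the inclusion $\bigcap_i\ker\theta_i\subset\bigcap_i\ker(t\theta_i)$, whose cokernel is killed by $t$. So $\alpha_M$ is a $t$-isogeny.

In general we use the resolution $M\to L(N\otimes\Omega^\bullet_{R_0})$ by linearizations \cite[\S6]{BO}. By the Poincar\'e lemma it is exact on every affine thickening. The crystal $L(N')$ has value $R_0\{\langle\tau_1,\dots,\tau_d\rangle\}\ho_{R_0}N'$, where the first factor is the completed PD-envelope of the diagonal. So the terms of the resolution are quasi-free. The de Rham complex of $L(N')$ modulo $p^r$ is a resolution of $N'/p^r$. The previous case thus applies to each of the finitely many terms, and the result follows for $M$.
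\end{proof}

\subsection{Crystalline sheaves}
A lisse $\Zp$-sheaf $\LL$ on $X$ and an $F$-isocrystal $\cE$ are \emph{associated}, and $\LL$ is \emph{crystalline}, if there is a Frobenius-equivariant isomorphism $\mathbb B_\cris(\cE)\simeq\LL\otimes\mathbb B_\cris$ on the pro-\'etale site of $X$ \cite{Fa,GR,GY}. Extend scalars along $\bA_\cris(U)\to\bA(U)$, for $U$ trivializing $\LL$. This gives isomorphisms
\begin{equation}\label{eq.assoc}
\cE(\bA(U))[1/t]\simeq\LL(U)\otimes_{\widehat\ZZ_p(U)}\bA(U)[1/t],
\end{equation}
functorial in $U$ and compatible with $G_k$ and Frobenius.

\begin{cor}\label{cor.assoc}
If $\LL$ and $\cE$ are associated and $M$ is quasi-free, then
\[
\Psi(\LL,M)\simeq Ru_*(\cE\otimes M)\,\ho\,B,
\]
functorially in $M$ and compatibly with $G_k$ and Frobenius.
\end{cor}

\begin{proof}
Cover $X_C$ by finitely many $U$ as in \eqref{eq.assoc}, and do the same for their pairwise fiber products. Before inverting $t$, both sides of \eqref{eq.assoc} are finitely presented over $\bA(U)$. So for large $s$ the products of $t^s$ with \eqref{eq.assoc} and with its inverse are defined integrally, agree on overlaps, and have composites $t^{2s}$.

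Reducing modulo $p^r$ and tensoring with $\bA_r(M)$, we get a $t$-isogeny $\bA_r(\cE\otimes M)\to\LL_r\otimes\bA_r(M)$. Divide the induced map $\Psi(\Zp,\cE\otimes M)\to\Psi(\LL,M)$ by $t^s$. The resulting isomorphism is independent of the choices, since two choices agree after multiplication by a power of $t$. Hence it is equivariant. Now apply Proposition \ref{prop.local}.
\end{proof}

\section{Primitive comparison and vanishing on the pro-\'etale site}

We use two known results on rigid spaces over $C$.

\begin{enumerate}
\item[(P)] If $g\colon X\to Y$ is proper and $\cG\in D^b_\zc(X,\Fp)$, then $Rg_*\cG\otimes\cO_Y^+/p\to Rg_*(\cG\otimes\cO_X^+/p)$ is an almost isomorphism (\cite[\S7]{Za}, \cite[Theorem 5.2.7]{ALM}).
\item[(V)] If $Z$ is affinoid and $\cG$ is a Zariski-constructible $\Fp$-sheaf, then $H^j(Z,\cG\otimes\cO_Z^+/p)$ is almost zero for $j>\dim Z$ (\cite[\S1.4 and \S7]{Za}).
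\end{enumerate}

\begin{thm}\label{thm.prim}
Let $f\colon\cX\to\cY$ be a proper morphism of smooth formal schemes. For $\cF\in D^b_\zc(X_C,\Zp)$ and $M$ quasi-free on $\cY_0$, the natural map
\[
\Psi(Rf_{k*}\cF,M)\lra Rf_*\Psi(\cF,f^*M)
\]
is an isomorphism.
\end{thm}

\begin{proof}
By \cite[Theorem 3.36]{BH}, $Rf_{k*}\cF$ is Zariski-constructible and its reduction modulo $p^r$ is $Rf_{k*}\cF_r$. It suffices to show that
\[
Rf_{k*}\cF_r\otimes^L\bA_r(M)\lra Rf_{k*}\bigl(\cF_r\otimes^L\bA_r(f^*M)\bigr)
\]
is a $t$-isogeny of complexes of sheaves on $Y_C$. For $M=\cO$ it is an almost isomorphism: filter by powers of $p$ and use \eqref{eq.A1} and (P).

In general, restrict to an affinoid perfectoid $U$ over a small open of $\cY$, and choose a lift $R_0\to\bA(U)$. Then the period sheaves of $M$ on $U$ and of $f^*M$ on $X\times_YU$ are both of the form $M(R_0)\otimes_{R_0}\bA_r$. So the cone is an additive functor of the module $M(R_0)$. It is almost zero for topologically free modules, since $Rf_{k*}$ commutes with direct sums. As in Lemma \ref{lem.perf}, its cohomology sheaves are therefore killed by $t^{c+1}$.
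\end{proof}

\begin{prop}\label{prop.artin}
Let $\cY$ be small, and let $M$ be a crystal with $M(R_0)$ topologically free. If $P$ is a perverse $\Qp$-sheaf on $Y_C$, then $H^j(\cY_0,\Psi(P,M))=0$ for $j>0$.
\end{prop}

\begin{proof}
The support of $\cH^{-s}(P)$ has dimension at most $s$. So it suffices to show that $H^j(\cY_0,\Psi(\cG,M))=0$ for $j>s$, when $\cG$ is a torsion-free Zariski-constructible $\Zp$-sheaf supported on a closed subspace of dimension at most $s$.

Put $H^j_r=H^j(Y_C,\cG_r\otimes\bA_r(M))$. The sheaf $\bA_1(M)=M(R_0)/p\otimes_{R_0/p}\bA_1$ is a direct sum of copies of $\cO_Y^+/p$. By (V) and induction on $r$, the module $H^j_r$ is almost zero for $j>s$.

It follows that the maps $H^s_{r+1}\to H^s_r$ are almost surjective. As $\cI$ is idempotent, the tower $(\cI H^s_r)_r$ has surjective transition maps. Hence $t$ kills $R^1\varprojlim H^s_r$. It also kills $\varprojlim H^j_r$ and $R^1\varprojlim H^j_r$ for $j>s$. The Milnor exact sequence gives the result.
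\end{proof}

\section{Comparison isomorphism for proper morphisms}

From now on $f\colon\cX\to\cY$ is a proper morphism of smooth formal schemes over $\cO_k$, and $\LL$ is associated with $\cE$.

\begin{thm}\label{thm.main}
For every quasi-free crystal $M$ on $\cY_0$ there is an isomorphism
\[
\Psi(Rf_{k*}\LL,M)\simeq Rf_*Ru_*(\cE\otimes f^*M)\,\ho\,B .
\]
It is functorial in $M$ and compatible with $G_k$. It commutes with the Frobenius maps from each side for $M$ to the same side for $F^*M$.
\end{thm}

\begin{proof}
Combine Theorem \ref{thm.prim} for $\cF=\LL$ with Corollary \ref{cor.assoc} for $f^*M$.
\end{proof}

\subsection{Arithmetic $\cD$-modules}\label{ss.D}
Fix a smooth lift $\cP$ of $\cY_0$ over $W$. For $m\geq1$ let $\cD^{(m)}$ be the $p$-adically completed ring of differential operators of level $m$ on $\cP$ \cite{Be96}, and let $\cD^\dagger=\varinjlim_m\cD^{(m)}[1/p]$.

The ring $\cD^{(m)}$ is locally topologically free over $\cO_\cP$. Left multiplication gives it an integrable connection, which is topologically quasi-nilpotent because $\partial_i^p\in p\cD^{(m)}$. So $\cD^{(m)}$ is a quasi-free crystal, on which $\cD^{(m)}$ acts from the right. Put
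\[
\Psi^{(m)}(\cF)=\Psi(\cF,\cD^{(m)}),\qquad
f_+^{(m)}\cE=Rf_*Ru_*(\cE\otimes f^*\cD^{(m)})[1/p][d_X].
\]
Let $\Psi^\dagger(\cF)$, $f_+\cE$ and $f_+\cE\,\ho\,B$ be the colimits over $m$ of $\Psi^{(m)}(\cF)$, $f_+^{(m)}\cE$ and $f_+^{(m)}\cE\,\ho\,B$.

After inverting $p$, the Spencer complexes of a convergent isocrystal over $\cD^{(m)}$ and $\cD^\dagger$ are resolutions (\cite[\S3]{Be90}, \cite[\S4.3]{Be00}). Hence, if $\cX_0\to\cY_0$ lifts to a morphism from a smooth formal $W$-scheme to $\cP$, then $f_+\cE$ is Berthelot's direct image of the right module $\omega\otimes\cE[1/p]$. In particular $\mathrm{id}_+\cE=\omega_\cP\otimes\cE[1/p]$.

A local section of a left $\cD^{(m)}$-module $M$ defines a morphism $\cD^{(m)}\to M$. By additivity we get
\begin{equation}\label{eq.proj}
\Psi^{(m)}(\cF)\otimes_{\cD^{(m)}}M\simeq\Psi(\cF,M)
\end{equation}
whenever $M$ is locally projective of finite type. The left $\cD^{(m+1)}$-module $F^*\cD^{(m)}$ has this property \cite[\S2.5, \S4.1]{Be00}. So the Frobenius of $\Psi$ becomes a map
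\[
\Psi^\dagger(\cF)\lra\Psi^\dagger(\cF)\otimes_{\cD^\dagger}F^*\cD^\dagger .
\]
In the same way we get a map $f_+\cE\to f_+\cE\otimes_{\cD^\dagger}F^*\cD^\dagger$. These are what we call the Frobenius maps of $\Psi^\dagger(\cF)$ and $f_+\cE$.

\begin{cor}\label{cor.D}
There are isomorphisms
\[
\Psi^{(m)}(Rf_{k*}\LL[d_X])\simeq f^{(m)}_+\cE\,\ho\,B,\qquad
\Psi^\dagger(Rf_{k*}\LL[d_X])\simeq f_+\cE\,\ho\,B .
\]
The first is linear over $\cD^{(m)}\ho_WA$, and the second is its colimit. Both are $G_k$-equivariant, and the second commutes with Frobenius.
\end{cor}

\begin{proof}
Take $M=\cD^{(m)}$ in Theorem \ref{thm.main}. The maps of towers used in its proof are maps of complexes of right modules over $\cD^{(m)}\otimes_WA/p^r$.
\end{proof}

\subsection{Lisse direct images}
If $\cY$ is small, we take $\cP=\Spf R_0$ with the Frobenius lift $T_j\mapsto T_j^p$. The value of $R^if_{\cris*}\cE$ on $\cP$ is $H^i_\cris(\cX_0/\cP,\cE)[1/p]$, with its Gauss--Manin connection and Frobenius. We say that $R^if_{\cris*}\cE$ \emph{is an $F$-isocrystal of rank $\rho$} if, on every small open, this module is projective of rank $\rho$ and its linearized Frobenius is bijective.

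\begin{thm}\label{thm.lisse}
Assume that $V_j=R^jf_{k*}\LL$ is lisse for $j\leq i$ and crystalline for $j<i$. Then $V_i$ is crystalline if and only if $R^if_{\cris*}\cE$ is an $F$-isocrystal of the same rank. In that case they are associated.
\end{thm}

\begin{proof}
We may assume that $\cY$ is small. Let $\Lambda=L(R_0)$ be the linearization of the structure sheaf. It carries an action of $R_0$, the linearized differential $\Lambda\to L(\Omega^1_{R_0})$, and a map $F^*\Lambda\to\Lambda$. These give each $\Psi(\cF,\Lambda)$ an $R_0$-module structure, a connection and a Frobenius.

On a local lift $\mathcal Q$ of $\cX_0$, the value of $f^*\Lambda$ is the completed PD-envelope of $\cX_0$ in $\mathcal Q\times\cP$. So the crystalline cohomology of $\cE\otimes f^*\Lambda$ over $W$ is $\mathsf C=R\Gamma_\cris(\cX_0/\cP,\cE)$, with its usual structures \cite[\S7]{BO}.

Suppose that a lisse sheaf $V$ on $Y$ is associated with $\cE'$. Theorem \ref{thm.main} for the identity map gives
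\begin{equation}\label{eq.deg0}
R\Gamma(\cY_0,\Psi(V,\Lambda))=\cE'(R_0)\,\ho\,B,
\end{equation}
in degree $0$. Hence the functor $R\Gamma(\cY_0,\Psi(-,\Lambda))$ sends $\tau^{<i}Rf_{k*}\LL$ to degrees $<i$. It also sends $\tau^{\geq i}Rf_{k*}\LL$ to degrees $\geq i$. Theorem \ref{thm.main} for $f$ now gives
\begin{equation}\label{eq.H0}
H^0(\cY_0,\Psi(V_i,\Lambda))\simeq H^i(\mathsf C\,\ho\,B).
\end{equation}
Represent $\mathsf C[1/p]$ by a \v Cech--de Rham complex of Banach $R_0[1/p]$-modules, and put $H=H^i(\mathsf C)[1/p]$. Each line $k_0t^s$ is a topological direct summand of $A[1/p]$. So $H$ embeds into the $G_k$-invariants of \eqref{eq.H0}.

Assume that $V_i$ is associated with $\cE'$. By \eqref{eq.deg0} and Lemma \ref{lem.inv}, these invariants are $\cE'(R_0)[1/p]$. So $H$ is finitely generated. By the open mapping theorem the coboundaries of degree $i$ are then closed, and $H^i(\mathsf C\,\ho\,B)=H\,\ho\,B$. Taking invariants gives $H\simeq\cE'(R_0)[1/p]$, compatibly with connection and Frobenius. These isomorphisms are functorial in the lift $\cP$, so they glue.

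Conversely, assume that $H$ is an $F$-isocrystal of the same rank as $V_i$. Let $U$ be the universal profinite \'etale cover of $Y$. By Lemma \ref{lem.perf}, restriction to $U$ embeds $H$ into
\[
D=\bigl(V_i(U)\otimes\Lambda(\bA(U))[1/t]\bigr)^{\pi_1(Y)} .
\]
Replacing $\bA$ by $\bA_\cris$ in this formula gives Brinon's module $D_\cris(V_i)$ \cite[Chapitre 8]{Br}. The endomorphism $\varphi^{n+1}$ of $D$ factors through the $R_0$-linear map $D_\cris(V_i)\to D$. Since $\varphi^{n+1}(H)$ generates $H$, the image of this map contains $H$. Thus the rank of $D_\cris(V_i)$ is at least that of $V_i$, on every small open. By \cite[\S1.3]{GY}, the rank of $D_\cris(V)$ is at most that of $V$, and equality on all such opens holds exactly when $V$ is crystalline.
\end{proof}

\begin{rk}
If $f$ is smooth, each $R^if_{\cris*}\cE$ is an $F$-isocrystal whose fibers are the crystalline cohomology groups of the fibers of $f$ \cite{Xu}. The ranks agree, by Theorem \ref{thm.main} applied to one fiber. So in the situation of \cite[Theorem 1.3]{TT}, Theorem \ref{thm.lisse} applies to every $i$ by induction.
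\end{rk}

\section{Comparison isomorphism for perverse direct images}

We keep the lift $\cP$ of \S\ref{ss.D}. Put $\cK=Rf_{k*}\LL[d_X]\in D^b_\zc(Y,\Qp)$ and $P_i={}^p\cH^i(\cK)$. We call a complex $\cK$ \emph{symmetric} if, over $k$, there are isomorphisms
\[
\cK\simeq\bigoplus_iP_i[-i]\qquad\text{and}\qquad P_{-i}\simeq P_i(i)\quad(i\in\ZZ).
\]
We call a perverse sheaf $P$ on $Y_C$ \emph{acyclic} if $R\Gamma(\cU_0,\Psi^\dagger(P))$ is concentrated in degree $0$ for every small open $\cU\subset\cY$. Direct summands and extensions of acyclic perverse sheaves are acyclic.

\begin{prop}\label{prop.count}
If $Rf_{k*}\LL[d_X]$ and $Rf_{k*}\LL^\vee[d_X]$ are symmetric, then every $P_i$ is acyclic.
\end{prop}

\begin{proof}
We may assume that $\cY$ is small, and it suffices to work at each sufficiently large level $m$. Put $N_q=H^q(\cY_0,f_+^{(m)}\cE)$ and $H_{ij}=H^j(\cY_0,\Psi^{(m)}(P_i))$. By Proposition \ref{prop.artin}, $H_{ij}=0$ for $j>0$.

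Corollary \ref{cor.D} and Proposition \ref{prop.fin} give a decomposition
\[
N_q\,\ho\,B\simeq\bigoplus_{i+j=q}H_{ij}
\]
which is $G_k$-equivariant and linear over $\Gamma(\cP,\cD^{(m)})\ho A$. By Lemma \ref{lem.inv}, $N_q=\bigoplus_{i+j=q}N_{ij}$ with $N_{ij}=H_{ij}^{G_k}$. The module $N_q\ho B$ is generated by $N_q$ over $(\Gamma(\cP,\cD^{(m)})\ho A)[1/t]$. So $H_{ij}$ is generated by $N_{ij}$, and it suffices to show that $N_{ij}=0$ for $j<0$.

Multiplication by $t^i$ identifies $\Psi^{(m)}(P_i(i))$ with $\Psi^{(m)}(P_i)$ equivariantly. Hence $N_{-i,j}\simeq N_{ij}$. Let $\ell$ be the length function of Proposition \ref{prop.dual}. Then
\[
s(\cE):=\sum_qq\,\ell(N_q)=\sum_{i,j}(i+j)\,\ell(N_{ij})=\sum_{i,j}j\,\ell(N_{ij})\leq0 .
\]
The sheaf $\LL^\vee$ is associated with $\cE^\vee$, so $s(\cE^\vee)\leq0$ as well. But $s(\cE^\vee)=-s(\cE)$ by Proposition \ref{prop.dual}. Therefore $s(\cE)=0$, and $\ell(N_{ij})=0$ for $j<0$. By the same proposition these $N_{ij}$ vanish.
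\end{proof}

\begin{lemma}\label{lem.alg}
Let $h\colon\mathsf X\to\mathsf Y$ be a proper morphism of $k$-varieties, with $\mathsf X$ smooth of pure dimension $d$. Let $V$ be a geometrically semisimple lisse $\Qp$-sheaf on $\mathsf X$. Then $Rh_*V[d]$ is symmetric, and its perverse cohomology sheaves are geometrically semisimple.
\end{lemma}

\begin{proof}
We use two theorems of Mochizuki \cite{Mo} on a semisimple local system on a smooth quasi-projective complex variety. First, its restriction to a smooth subvariety is semisimple. Second, its direct image under a projective morphism satisfies relative hard Lefschetz and has semisimple perverse cohomology. These statements can be checked Zariski-locally, so quasi-projectivity may be dropped. They transfer to geometrically semisimple $\Qp$-sheaves by the Lefschetz principle and \cite[\S6.1]{BBD}.

If $h$ is projective, the Lefschetz operator is defined over $k$. Deligne's criterion \cite{De} then splits $Rh_*V[d]$ over $k$, and the lemma follows.

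In general we use induction on $d$. By Chow's lemma and principalization of ideals, a sequence of blow-ups with smooth centers makes $\mathsf X$ projective over $\mathsf Y$. So it suffices to descend the assertion along one blow-up $b$, with center $\mathsf Z$ of codimension $c$. We have
\[
R(hb)_*b^*V[d]\simeq Rh_*V[d]\oplus\bigoplus_{j=1}^{c-1}\bigl(Rh_*(V|_{\mathsf Z})[d-c]\bigr)(-j)[c-2j].
\]
The last sum is symmetric, by the induction hypothesis and the substitution $j\mapsto c-j$. Being the sum of its shifted perverse cohomology sheaves is a property that passes to direct summands, and so is geometric semisimplicity. The isomorphisms $P_{-i}\simeq P_i(i)$ for $Rh_*V[d]$ follow by Krull--Schmidt cancellation.
\end{proof}

\begin{thm}\label{thm.perv}
Assume that $(f_k,\LL)$ is algebraic. Then every $P_i$ is acyclic, and there is a canonical isomorphism
\[
\Psi^\dagger(P_i)\simeq\cH^i(f_+\cE)\,\ho\,B
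\]
of right $\cD^\dagger$-modules, compatible with $G_k$ and Frobenius. It induces $\Psi^\dagger(P_i)^{G_k}\simeq\cH^i(f_+\cE)$.
\end{thm}

\begin{proof}
Let $(f_k,\LL[1/p])$ come from $h\colon\mathsf X\to\mathsf Y$ and a lisse sheaf $V$ on $\mathsf X$. Analytification commutes with proper direct images and is perverse $t$-exact \cite[\S\S3--4]{BH}.

Let $V_\nu$ be the Jordan--H\"older factors of $V$. They are geometrically semisimple, because the geometric fundamental group is normal in the arithmetic one. Their restrictions to $X$ are subquotients of $\LL[1/p]$. So they are crystalline, since this property can be checked at classical points \cite[Theorem 1.1]{GY}.

By Lemma \ref{lem.alg} and Proposition \ref{prop.count}, the perverse direct images of each $V_\nu$ are acyclic on $Y_C$. They are geometrically semisimple, so all their simple constituents on $\mathsf Y_{\bar k}$ are acyclic too. By the long exact sequences of perverse cohomology, $P_i|_{Y_C}$ is a successive extension of restrictions of such constituents. Hence $P_i$ is acyclic.

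The perverse truncation triangles of $\cK$ now give canonical isomorphisms
\[
H^0(\cU_0,\Psi^\dagger(P_i))\simeq H^i(\cU_0,\Psi^\dagger(\cK))
\]
for all small $\cU$. By naturality they commute with $G_k$ and Frobenius. We conclude by Corollary \ref{cor.D} and Proposition \ref{prop.fin}.
\end{proof}

\begin{rk}
Let $k$ be finite over $\Qp$, let $f_k$ be projective and let $\LL$ be constant. Yang \cite[\S3]{Ya} proves relative hard Lefschetz in this rigid analytic setting, so $\cK$ is symmetric. By Proposition \ref{prop.count}, the conclusion of Theorem \ref{thm.perv} then holds without any algebraicity assumption.
\end{rk}

\begin{cor}\label{cor.leray}
In the situation of Theorem \ref{thm.perv}, assume that $\cY$ is proper. Then $H^a(Y_C,P_i)$ is a crystalline representation, and there is a Frobenius-equivariant isomorphism
\[
D_\cris\bigl(H^a(Y_C,P_i)\bigr)\simeq H^a\bigl(\cP,\cH^i(f_+\cE)\otimes^L_{\cD^\dagger}\cO_\cP[1/p]\bigr).
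\]
\end{cor}

\begin{proof}
Theorem \ref{thm.prim} for $\cY\to\Spf\cO_k$ gives $R\Gamma(Y_C,P_i)\otimes B\simeq R\Gamma(\cY_0,\Psi(P_i,\cO))$.

Consider the augmented Spencer complex $\cD^{(m)}\otimes\bigwedge^\bullet\mathcal T_\cP\to\cO_\cP$. On a small open and after inverting $p$, it is a bounded exact complex of projective Banach modules, hence contractible. So some power of $p$ is $R_0$-linearly null-homotopic on it, and the same power kills its cohomology after applying $\bA_r(-)$. With \eqref{eq.proj} we obtain
\[
\Psi(P_i,\cO)\simeq\Psi^\dagger(P_i)\otimes^L_{\cD^\dagger}\cO_\cP[1/p].
\]
By functoriality in the crystal, this respects Frobenius.

Now insert Theorem \ref{thm.perv} and compute with a finite covering by small opens. At level $m$, the \v Cech--Spencer complex of the coherent module $\cH^i(f_+^{(m)}\cE)$ is a complex of Banach spaces. Its cohomology is finite-dimensional by Berthelot's finiteness theorem \cite[\S3.5]{Be02}, and therefore commutes with $\ho\,B$. Hence $H^a(Y_C,P_i)\otimes B$ is the scalar extension to $B$ of the right-hand side of the corollary. Applying $\varphi^{n+1}\colon B\to B_\cris$ finishes the proof.
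\end{proof}

\section{Appendix: finiteness and duality for $f_+\cE$}

We collect here the facts on $f_+\cE$ used above. They follow from the theorems of Berthelot and Virrion, after a Frobenius twist which takes care of ramification. For a $k_0$-Banach space $N$ we write $N\ho B=(N\ho_{k_0}A[1/p])[1/t]$.

\begin{lemma}\label{lem.inv}
The functor $N\mapsto N\ho B$ preserves injections, and $(N\ho B)^{G_k}=N$.
\end{lemma}

\begin{proof}
For the first assertion use an orthonormal basis of $A[1/p]$. For the second use an orthonormal basis of $N$, for a suitable equivalent norm. The coordinates of an invariant element are $t^{-s}b_j$ with $b_j\to0$. They lie in $B^{G_k}=k_0$, so they tend to $0$ in $k_0$.
\end{proof}

From now on $\cY$ is small, of dimension $d$. Put $D=\Gamma(\cP,\cD^{(m)})[1/p]$ and $N_q(\cE)=H^q(\cY_0,f_+^{(m)}\cE)$.

\begin{prop}\label{prop.fin}
The complex $f_+^{(m)}\cE$ is bounded with coherent cohomology. The $D$-module $N_q(\cE)$ is finitely generated, and
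\[
H^q(\cY_0,f_+^{(m)}\cE\,\ho\,B)=N_q(\cE)\,\ho\,B .
\]
The $G_k$-invariants of the colimit of these modules over $m$ are $\Gamma(\cY_0,\cH^q(f_+\cE))$.
\end{prop}

\begin{proof}
The complex $Rf_*Ru_*(\cE\otimes f^*\cD^{(m)})$ is derived $p$-complete. Its reduction modulo $p$ has a finite filtration with graded pieces
\[
Rf_*(\Omega^j_{\cX_0}\otimes\cE/p)\otimes_{\cO_{\cY_0}}\cD^{(m)}/p\,[-j].
\]
These are bounded with coherent cohomology, since $f$ is proper. So the same holds for the complex itself \cite[\S3.2]{Be02}.

Its cohomology groups on $\cY_0$ are thus finitely generated over the noetherian $p$-complete ring $\Gamma(\cP,\cD^{(m)})$. In particular they are $p$-complete with bounded torsion. As $A$ is topologically free over $W$, their formation commutes with $\ho_WA$.

By noetherianity, the kernel of the map from $N_q(\cE)$ to the colimit dies at a finite level. We may therefore replace the inductive system by one with injective transition maps, and apply Lemma \ref{lem.inv}.
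\end{proof}

Put $\cP'=\cP\otimes_{W,\sigma^n}\cO_k$, and let $D'=D\otimes_{k_0,\sigma^n}k$ be the corresponding ring of operators on $\cP'$. Filter $D'$ first $\pi$-adically and then by order. The resulting graded ring is commutative and a complete intersection, so $D'$ is Auslander--Gorenstein \cite{Bj}.

Let $\mathcal C^j$ be the Serre category of finitely generated $D'$-modules with $\Ext^l(-,D')=0$ for $l<j$. By \cite[\S2]{YZ}, the objects of $\mathcal C^d/\mathcal C^{d+1}$ have finite length, and $\Ext^d(-,D')$ is a duality between the right and left versions of this category. For a $D$-module $N$ with $N\otimes k\in\mathcal C^d$, let $\ell(N)$ be the length of $N\otimes k$ in the quotient category.

\begin{prop}\label{prop.dual}
The function $\ell$ is defined and additive on direct summands of the $N_q(\cE)$, and it is positive on the nonzero ones. For $m$ large enough, $\ell(N_{-q}(\cE^\vee))=\ell(N_q(\cE))$ for all $q$.
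\end{prop}

\begin{proof}
\emph{Step 1: a de Rham description.} Let $\cX_1=\cX\otimes\cO_k/p$. The $p^n$-th power map of $\cO_k/p$ kills $\pi$. So the $n$-th Frobenius twist of $\cX_1$ is $\cX_1'=\cX_0\otimes_{\kappa,\sigma^n}\cO_k/p$. Let $\cG$ be the pullback of $\cE\otimes f^*\cD^{(m)}$ to $\cX_1'/\cO_k$. By flat base change,
\[
N_q(\cE)\otimes k=H^{q+d_X}_\cris(\cX_1'/\cO_k,\cG)[1/p].
\]

Pullback along the relative Frobenius $\cX_1\to\cX_1'$ does not change this group. This is a local question, so we may lift the relative Frobenius by $T_i\mapsto T_i^{p^n}$. The de Rham complex of the pullback of $\cG$ is then the sum, over $a\in\{0,\dots,p^n-1\}^{d_X}$, of the Koszul complexes of the operators $a_i+p^n\theta_i$. If $a_i\neq0$, this operator is $a_i$ times an automorphism. The summand $a=0$ is isogenous to the de Rham complex of $\cG$.

Choose a lift $\cY\to\cP'$ of the relative Frobenius of $\cY\otimes\cO_k/p$, and let $g\colon\cX\to\cP'$ be its composite with $f$. Then $g$ is proper. Let $\cE'$ be the module with connection on $\cX$ defined by the pullback of $\cE$ along $\cX_1\to\cX_1'\to\cX_0$. We have shown that
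\[
N_q(\cE)\otimes k=H^{q+d_X}\bigl(\cX,\Omega^\bullet_\cX\otimes\cE'\,\ho\,g^*\cD^{(m)}_{\cP'}\bigr)[1/p].
\]
In the colimit over $m$, this is the $q$-th cohomology of Berthelot's $g_+(\omega_\cX\otimes\cE'[1/p])$.

Let $P'$ be the generic fiber of $\cP'$, and let $\Delta\subset D'$ be the ring of operators of finite order. Put
\[
M_q(\cE)=H^{q+d_X}\bigl(X,\Omega_X^\bullet\otimes\cE'\otimes_{\cO(P')}\Delta\bigr).
\]
Each $R\Gamma(\cX,\Omega^j_\cX\otimes\cE')$ is perfect over $\cO(\cP')$, and $D'$ is flat over $\Delta$ \cite[\S3.3]{Be96}. Hence
\begin{equation}\label{eq.alg}
N_q(\cE)\otimes k\simeq M_q(\cE)\otimes_\Delta D' .
\end{equation}

\emph{Step 2: holonomicity.} We repeat Kashiwara's argument \cite{Ka}. Filter the complex defining $M_q(\cE)$ by the order of the operator minus the degree of the form. The graded complex is the direct image of the Koszul complex of the section $(x,\xi)\mapsto g^*\xi$ on $X\times_{P'}T^*P'$, tensored with $\cE'$. Its cohomology is finitely generated over $\operatorname{gr}\Delta$ and is supported on the image $\Sigma\subset T^*P'$ of the zero locus of that section. So $M_q(\cE)$ is finitely generated, with characteristic variety contained in $\Sigma$.

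The Liouville form of $T^*P'$ pulls back to zero on the zero locus. By resolution of singularities and generic smoothness \cite[\S2]{BH}, it vanishes on a dense open subset of $\Sigma$. So $\Sigma$ is isotropic and $\dim\Sigma\leq d$.

The ring $\Delta$ has global dimension $d$, and the grade of a finitely generated $\Delta$-module is the codimension of its characteristic variety \cite[\S1]{MN}. Hence $\Ext^j(M_q(\cE),\Delta)=0$ for $j\neq d$. By \eqref{eq.alg} and flatness, the same vanishing holds over $D'$ for $N_q(\cE)\otimes k$ and its direct summands. A nonzero summand thus lies in $\mathcal C^d$ but not in $\mathcal C^{d+1}$. This proves the first assertion.

\emph{Step 3: duality.} By Virrion's theorem \cite{Vi}, the direct image of coherent $\cD^\dagger$-modules under a proper morphism of smooth formal $\cO_k$-schemes commutes with duality. By the Spencer resolution, the dual of the convergent isocrystal $\cE'[1/p]$ is $\cE'[1/p]^\vee$.

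Identify left and right modules by transposition in the coordinates of $\cP'$. Then $M_{-q}(\cE^\vee)$ and $\Ext^d(M_q(\cE),\Delta)$ become isomorphic over $\Gamma(\cP',\cD^\dagger)$. They are finitely presented, so they are already isomorphic over $D'$ for large $m$. Since $\Ext^d(-,D')$ and transposition preserve lengths in $\mathcal C^d/\mathcal C^{d+1}$, the second assertion follows.
\end{proof}

\end{document}
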